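\documentclass[10pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsthm, amsfonts, amsmath, amssymb}
\usepackage[title]{appendix}
\usepackage{hyperref}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ch}{ch}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Ham}{\mathbb H}
\newcommand{\tS}{\widetilde\Sigma}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{On the index of non-orientable minimal surfaces\\ in the three-sphere}
\author{Claude}
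\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Urbano's theorem determines the least Morse index of a closed orientable minimal surface in the round three-sphere other than a great sphere. We solve the corresponding problem for non-orientable surfaces: their index is at least seven. The bound is attained by the Lawson Klein bottle, and it improves the recent lower bound six of Carlotto. The proof has two new ingredients. A quaternionic Borsuk--Ulam argument shows that a surface of index six has area at most $12\pi$, which excludes odd Euler characteristic. A loop group deformation joins every minimal Klein bottle to one containing a great circle, whose index is then estimated by means of nodal domains.
\end{abstract}

\section{Introduction}

\subsection{Overview and main results}

Let $\Sigma$ be a closed connected surface and $u\colon\Sigma\to\Sph^3$ a minimal immersion into the unit sphere of $\R^4$. The \textit{Morse index} $\Ind(\Sigma)$ counts the independent normal variations which decrease the area to second order. The \textit{nullity} $\Nul(\Sigma)$ is the dimension of the space of Jacobi fields. A basic question is how small the index can be. We first recall what is known.

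\medskip

1) \textit{Orientable surfaces.} A great sphere has index one \cite{simons}. Urbano \cite{urbano} proved that any other orientable surface has index at least five, with equality only for the Clifford torus. This theorem is one of the ingredients in the proof of the Willmore conjecture \cite{mn}. The Lawson surface $\xi_{g,1}$ of genus $g\geqslant2$ has index $2g+3$ \cite{kw}. Recently Carlotto \cite{carlotto} showed that no embedded surface has index six.

\medskip

2) \textit{Non-orientable examples.} Lawson \cite{lawson} proved that every closed non-orientable surface except $\R P^2$ admits a minimal immersion into $\Sph^3$. The simplest example is the Klein bottle $\tau_{2,1}$, parametrized by
\begin{equation}\label{eq:lawson}
u(s,t)=(\cos t\,e^{is},\ \sin t\,e^{2is})\in\C^2 .
\end{equation}
The indices of the Lawson tori and Klein bottles were studied by Morozov and Penskoi \cite{mp}. The index of $\tau_{2,1}$ is seven, see Appendix~\ref{sec:lawson}. One half of $\tau_{2,1}$ is a M\"obius band bounded by a great circle. Bernstein and Ketover \cite{bk} showed that this band has the least Dirichlet index among the minimal surfaces with the same boundary, hemispheres excepted.

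\medskip

3) \textit{Lower bounds in the non-orientable case.} Urbano's argument uses a first eigenfunction of constant sign, and the normal bundle of a non-orientable surface has no such section. The known bounds rely instead on harmonic $1$-forms, following Ros \cite{ros} and Savo \cite{savo}. Chen \cite{chen} extended Savo's estimate to one-sided hypersurfaces. The best result so far is due to Carlotto \cite{carlotto}, who proved that every closed non-orientable minimal surface in $\Sph^3$ has index at least six.

\medskip

Thus the least index of a non-orientable surface is either six or seven. Our main result decides between the two.

\begin{theorem}\label{th:main}
Let $u\colon\Sigma\to\Sph^3$ be a minimal immersion of a closed connected non-orientable surface. Then
$$
\Ind(\Sigma)\geqslant7 .
$$
Equality holds for the Lawson Klein bottle $\tau_{2,1}$.
\end{theorem}

The method of harmonic forms gives this bound when $\chi(\Sigma)\leqslant-2$, see Corollary~\ref{cor:six}. The two remaining topological types need different arguments. The case $\chi(\Sigma)=-1$ is covered by the following theorem, which holds for any topology.

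\begin{theorem}\label{th:area}
Let $\Sigma$ be as in Theorem~\ref{th:main}. If $\Area(\Sigma)>12\pi$, then the Jacobi operator has at least three eigenvalues less than $-2$, and $\Ind(\Sigma)\geqslant7$. The area assumption is satisfied whenever $\chi(\Sigma)$ is odd.
\end{theorem}

The area of $\tau_{2,1}$ is less than $12\pi$, so this approach cannot work for Klein bottles. For them we prove the following deformation theorem.

\begin{theorem}\label{th:deform}
Let $u$ be a minimal immersion of the Klein bottle into $\Sph^3$. There is a smooth family $u^t$, $t\in[0,1]$, of minimal immersions of the Klein bottle, all inducing the same conformal structure, such that $u^0$ is congruent to $u$, while $u^1$ contains a great circle and is invariant under the half-turn about it.
\end{theorem}

We then show that $u^1$ has index at least seven, and that the condition $\Ind=6$ would persist along the family. This yields

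\begin{theorem}\label{th:klein}
Every minimal Klein bottle in $\Sph^3$ has index at least seven.
\end{theorem}

\subsection{Discussion and open problems}

1) \textit{On the proof of Theorem~\ref{th:area}.} We use meromorphic functions as test maps, as in the papers of Hersch \cite{hersch} and Yang and Yau \cite{yy}. For non-orientable minimal surfaces such test maps were used by Ross \cite{ross}. They must commute with the antipodal map, so they cannot be balanced by M\"obius transformations. We let the test map vary in a quaternionic linear system instead. A map orthogonal to two given eigenfunctions exists because a certain Dirac operator on $\Ham P^2$ has odd index.

\medskip

2) \textit{On the proof of Theorem~\ref{th:klein}.} The deformation is built from standard tools: polynomial Killing fields \cite{ps,hitchin,bfpp} and the dressing action \cite{bp}. The point is to dress in a direction compatible with the glide reflection defining the Klein bottle. In the symmetric case we count nodal domains of the linear functions vanishing on the great circle. We borrow this device from Bernstein and Ketover \cite{bk}, who applied it to surfaces bounded by a great circle.

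\medskip

3) \textit{The equality case.} We do not classify the surfaces of index seven. By Proposition~\ref{pr:general} they satisfy $\chi(\Sigma)\geqslant-4$. The analogy with Urbano's theorem suggests

\begin{conjecture}
The Lawson Klein bottle $\tau_{2,1}$ is the only closed non-orientable minimal surface of index seven in $\Sph^3$.
\end{conjecture}

\subsection{Plan of the paper}

Notation is fixed in \S\ref{sec:def}. In \S\ref{sec:general} we recall the estimate given by harmonic forms. Theorem~\ref{th:area} is proved in \S\ref{sec:area}. In \S\ref{sec:klein} we prove Theorems~\ref{th:deform} and~\ref{th:klein} and deduce Theorem~\ref{th:main}. Appendix~\ref{sec:lawson} contains the computation of the index of $\tau_{2,1}$.

\section{Notation and definitions}\label{sec:def}

The following conventions are used throughout.

\begin{itemize}
\item $u\colon\Sigma\to\Sph^3$ is a minimal immersion of a closed connected non-orientable surface.

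\item $\tS$ is the orientable two-sheeted cover of $\Sigma$, $\iota$ is its deck involution, and $\gamma=1-\chi(\Sigma)$ is the genus of $\tS$. A function, form or vector field on $\tS$ is \emph{odd} if it changes sign under $\iota$. Integrals are taken over $\tS$ unless another domain is indicated.

\item $\nu\colon\tS\to\R^4$ is a unit normal field; it is odd. The shape operator is $A=-d\nu$, and the Gauss curvature is $K=1-\frac12|A|^2$. For $e\in\R^4$ we put $u_e=\langle u,e\rangle$ and $\nu_e=\langle\nu,e\rangle$.

\item Normal vector fields on $\Sigma$ are identified with odd functions on $\tS$. The \emph{Jacobi operator} is $-\Delta-|A|^2-2$ acting on odd functions. Its quadratic form is
$$
Q(f)=\int\bigl(|\nabla f|^2-(|A|^2+2)f^2\bigr).
$$
The numbers of its negative and zero eigenvalues are $\Ind(\Sigma)$ and $\Nul(\Sigma)$.

\item $P(f)=\int\bigl(|\nabla f|^2-|A|^2f^2\bigr)=Q(f)+2\int f^2$. For a vector function, $P$ is the sum of the values of $P$ on its components.
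\end{itemize}

A non-orientable surface does not cover a great sphere, so $A\not\equiv0$. The Hopf differential is holomorphic. Hence $\gamma\geqslant1$, and $A$ is invertible outside a finite set \cite{lawson}. Also $u(\Sigma)$ spans $\R^4$. We need three standard facts.

\begin{claim}\label{cl:basic}
1) The functions $\nu_e$ form a four-dimensional space of eigenfunctions of the Jacobi operator with eigenvalue $-2$.

2) For a skew-symmetric matrix $T$ the function $\langle Tu,\nu\rangle$ is a Jacobi field, called a \emph{rotational} one. If it vanishes identically and $T\ne0$, then $Tu$ is a non-zero Killing field on $\Sigma$. In particular, $\Nul(\Sigma)\geqslant6$ for $\gamma\geqslant2$ and $\Nul(\Sigma)\geqslant5$ for $\gamma=1$.

3) If $Q\leqslant0$ on a space of odd $H^1$ functions of dimension greater than $\Ind(\Sigma)$, then this space contains a non-zero Jacobi field.
\end{claim}

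\begin{proof}
1) We have $\Delta\nu+|A|^2\nu=0$. If $\nu_e\equiv0$, then $A\nabla u_e=0$. So $u_e$ is constant and $e=u_eu$, which forces $e=0$.

2) The space of Killing fields is trivial for $\gamma\geqslant2$ and at most one-dimensional on a Klein bottle.

3) Take a non-zero element orthogonal to all eigenfunctions with negative eigenvalue.
\end{proof}

\section{The general lower bound}\label{sec:general}

The following estimate is of the type obtained by Carlotto \cite[Theorem~1.5]{carlotto}, and we claim no novelty for it. We include a proof, since we need the term containing the nullity.

\begin{proposition}\label{pr:general}
We have $3\Ind(\Sigma)\geqslant\Nul(\Sigma)+\gamma+10$.
\end{proposition}

\begin{proof}
Let $f$ be a function and $X$ a tangent vector field on $\tS$. The derivative of the $\R^4$-valued function $W=fu+X$ along a tangent vector $v$ is
$$
\langle\nabla f-X,v\rangle u+(\nabla_vX+fv)+\langle AX,v\rangle\nu .
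$$
We use $|AX|^2=\frac12|A|^2|X|^2$ and the Bochner formula $\int(|\nabla X|^2+K|X|^2)=\int((\dv X)^2+(\curl X)^2)$. After an integration by parts we get
\begin{equation}\label{eq:identity}
P(W)=\int\bigl((\dv X+2f)^2+(\curl X)^2\bigr)+Q(f).
\end{equation}

Let $f$ run over the span of the odd eigenfunctions with non-positive eigenvalue. Let $X$ run over the odd solutions of $\dv X=-2f$, $\curl X=0$. Solutions exist because $\int f=0$, and they are unique up to odd harmonic fields. The latter form a space of dimension $\gamma$, since the Hodge star exchanges odd and even harmonic forms. We obtain a space $\mathcal N$ of odd vector functions with $\dim\mathcal N=\Ind(\Sigma)+\Nul(\Sigma)+\gamma$. By \eqref{eq:identity}, $P\leqslant0$ on $\mathcal N$.

The functions $T\nu$, with $T$ a symmetric matrix, lie in the kernel of $P$. Suppose that $T\nu=fu+X\in\mathcal N$. Differentiating $\langle T\nu,\nu\rangle=0$ gives $AX=0$. Hence $X=0$, $f=-\frac12\dv X=0$, and $T=0$ by part~1) of Claim~\ref{cl:basic}. Therefore $P\leqslant0$ on a space of dimension $\dim\mathcal N+10$. On this space the sum of the values of $Q$ on the four components is negative definite. Thus $\dim\mathcal N+10\leqslant4\Ind(\Sigma)$.
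\end{proof}

Together with part~2) of Claim~\ref{cl:basic} this gives

\begin{corollary}\label{cor:six}
We always have $\Ind(\Sigma)\geqslant6$, and $\Ind(\Sigma)\geqslant7$ if $\gamma\geqslant3$. If $\gamma=1$ and $\Ind(\Sigma)=6$, then $\Nul(\Sigma)\leqslant7$.
\end{corollary}

\section{Index of surfaces of large area}\label{sec:area}

Theorem~\ref{th:area} will be derived from an inequality valid for any metric on $\Sigma$.

\begin{proposition}\label{pr:hersch}
Let $q$ be a smooth function on $\Sigma$. Suppose that $-\Delta-q$ has at most two negative eigenvalues on odd functions on $\tS$. Then $\int q\leqslant8\pi(\gamma+5)$.
\end{proposition}

\subsection{A quaternionic Borsuk--Ulam theorem}

The group $Sp(1)$ acts on the unit sphere $\Sph^{11}\subset\Ham^3$ by scalar multiplication and on $\operatorname{Im}\Ham=\R^3$ by conjugation.

\begin{proposition}\label{pr:bu}
Every continuous $Sp(1)$-equivariant map $\Sph^{11}\to\R^3\oplus\R^3$ has a zero.
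\end{proposition}

\begin{proof}
Let $\mathcal H\to\Ham P^2$ be the bundle of quaternion algebras associated with the action of $Sp(1)$ on $\Ham$ by conjugation. An equivariant map without zeros gives two imaginary sections $v_1,v_2$ of $\mathcal H$ without common zeros. We may assume that they are smooth and that $|v_1|^2+|v_2|^2=1$. On $\mathcal H\otimes_\R\C$ define an antilinear map by
$$
J\eta=v_1\bar\eta+\sqrt{-1}\,\bar\eta\,v_2 ,
$$
where the bar and $\sqrt{-1}$ refer to the factor $\C$. Then $J^2\eta=v_1^2\eta+\eta v_2^2=-\eta$. So $\mathcal H\otimes\C$ is a quaternionic bundle. The half-spinor bundles of a spin $8$-manifold are real. Consequently, the Dirac operator of $\Ham P^2$ twisted by $\mathcal H\otimes\C$ has even index \cite{ah}.

On the other hand, $\mathcal H\otimes\C$ is the tensor square of the tautological complex $2$-plane bundle. Let $\pm w$ be the Chern roots of the latter. The class $c=w^2$ generates the cohomology ring, and the total Pontryagin class of $\Ham P^2$ is $(1+c)^6(1+4c)^{-1}=1+2c+7c^2$ \cite{bh}. Hence
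$$
\hat A(\Ham P^2)=1-\frac c{12},\qquad \ch(\mathcal H\otimes\C)=2+2\cosh2w=4+4c+\frac43c^2 .
$$
By the Atiyah--Singer theorem the index is $\pm(\frac43-\frac13)=\pm1$. This is a contradiction.
\end{proof}

\subsection{The test maps}

\begin{proof}[Proof of Proposition~\ref{pr:hersch}]
For a meromorphic function $\psi$ on $\tS$ put $\psi^\dagger=\overline{\psi\circ\iota}$. By a theorem of Witt \cite{witt}, $-1$ is a sum of two squares in the function field of a real curve without real points. Equivalently, there is a meromorphic function $h$ with $hh^\dagger=-1$. The antilinear map $J\psi=h\psi^\dagger$ satisfies $J^2=-1$.

Let $D_0$ be the pole divisor of $h$. Fix $p\in\tS$ and put $D=D_0+n(p+\iota p)$ with $n\in\Z$. Then $\iota D=D+(h)$, so $J$ preserves the space
$$
\mathcal L(D)=\{\psi\colon(\psi)+D\geqslant0\}.
$$
In particular, this space has even complex dimension. For large $n$ the Riemann--Roch theorem then gives $\deg D\equiv\gamma+1\pmod2$. Hence we can choose $n$ so that $\deg D=\gamma+5$. For this choice $\dim_\C\mathcal L(D)\geqslant6$, and we fix a quaternionic subspace $\Ham^3\subset\mathcal L(D)$.

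For $\psi\in\Sph^{11}\subset\Ham^3$ the function $\varphi=J\psi/\psi$ has degree at most $\gamma+5$ and satisfies $\varphi^\dagger=-1/\varphi$. Composing it with the inverse stereographic projection, we get an odd map $\Phi_\psi\colon\tS\to\Sph^2$ with
$$
\int|\nabla\Phi_\psi|^2=8\pi\deg\varphi\leqslant8\pi(\gamma+5).
$$
If $\psi$ is replaced by $\alpha\psi+\beta J\psi$ with $|\alpha|^2+|\beta|^2=1$, then $\varphi$ is replaced by $(\bar\alpha\varphi-\bar\beta)/(\alpha+\beta\varphi)$. Thus $\psi\mapsto\Phi_\psi$ is equivariant with respect to the double cover $Sp(1)\to SO(3)$.

Let $f_1,f_2$ be the first two odd eigenfunctions of $-\Delta-q$. The map
$$
\psi\mapsto\Bigl(\int f_1\Phi_\psi,\ \int f_2\Phi_\psi\Bigr)\in\R^3\oplus\R^3
$$
is equivariant, and it is continuous by dominated convergence. By Proposition~\ref{pr:bu} it vanishes at some $\psi$. For this $\psi$ we have $\int q=\int q|\Phi_\psi|^2\leqslant\int|\nabla\Phi_\psi|^2$.
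\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:area}]
By the Gauss--Bonnet theorem, $\int|A|^2=4\Area(\Sigma)+8\pi(\gamma-1)$. If $\Area(\Sigma)>12\pi$, this exceeds $8\pi(\gamma+5)$. Proposition~\ref{pr:hersch} with $q=|A|^2$ gives three eigenvalues of the Jacobi operator below $-2$. Adding the functions $\nu_e$, we obtain $\Ind(\Sigma)\geqslant7$.

Now let $\chi(\Sigma)$ be odd. By Banchoff's theorem \cite{banchoff}, the number of triple points of a generic immersion of $\Sigma$ into $\R^3$ is congruent to $\chi(\Sigma)$ modulo~$2$. Approximate $u$ by generic immersions in $C^1$. They are injective on disks of a fixed radius, so the three preimages of a triple point stay apart. Hence some $e\in\Sph^3$ has $k\geqslant3$ preimages in $\Sigma$.

It remains to apply the Li--Yau inequality \cite{ly} in its strict form. From $\Delta u_e=-2u_e$ and $|\nabla u_e|^2=1-u_e^2-\nu_e^2$ we get
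$$
\Delta\log(1-u_e)=-1+\frac{\nu_e^2}{(1-u_e)^2}
$$
away from $u^{-1}(e)$. Near each preimage $1-u_e$ is asymptotic to one half of the squared distance. Integration over $\Sigma$ gives
$$
\Area(\Sigma)=4\pi k+\int_\Sigma\frac{\nu_e^2}{(1-u_e)^2}>12\pi.\qedhere
$$
\end{proof}

\section{Index of Klein bottles}\label{sec:klein}

In this section $\Sigma$ is a Klein bottle. We choose a conformal coordinate $z=x+iy$ so that
$$
\tS=\C/(2a\Z+ib\Z),\qquad\iota(z)=\bar z+a,\qquad a,b>0.
$$
The Hopf differential is a non-zero constant multiple of $dz^2$, and the second fundamental form is odd. Hence, after rescaling $z$ and choosing the sign of $\nu$, the two fundamental forms are
\begin{equation}\label{eq:forms}
e^{2\omega}|dz|^2\qquad\text{and}\qquad2\,dx\,dy .
\end{equation}
Here $\omega\circ\iota=\omega$ and $|A|^2=2e^{-4\omega}$. The Gauss equation reads
\begin{equation}\label{eq:sinh}
\omega_{xx}+\omega_{yy}+2\sinh2\omega=0 .
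\end{equation}
Differentiating it, we find that $(\Delta+|A|^2+2)\omega_x=0$. Note that $\omega_x$ is even, so it does not represent a normal field on $\Sigma$. Finally, put $r(z)=-\bar z$.

\subsection{The symmetric case}

The goal of this subsection is

\begin{proposition}\label{pr:sym}
If $\omega\circ r=\omega$, then $\Ind(\Sigma)\geqslant7$.
\end{proposition}

Assume that $\omega\circ r=\omega$. Then $r$ preserves the first form in \eqref{eq:forms} and reverses the second one. So there is $R\in O(4)$ with $u\circ r=Ru$ and $\nu\circ r=-R\nu$. On the line $x=0$ the map $R$ fixes $u,u_y$ and reverses $u_x,\nu$. We may therefore assume that $R=\diag(1,1,-1,-1)$. Thus the line $x=0$ is mapped onto a great circle, and $R$ is the half-turn about it.

The cylinder $C=\{0\leqslant x\leqslant a\}\subset\tS$ is a fundamental domain for $\iota$. It carries the isometric involution $\sigma=\iota\circ r\colon z\mapsto a-z$, and
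$$
u\circ\sigma=Ru,\qquad\nu\circ\sigma=R\nu .
$$
The functions $\nu_1,\nu_2,u_3,u_4,\omega_x$ vanish on $\partial C$. The first two of them are $\sigma$-even, and the other three are $\sigma$-odd.

\begin{proposition}\label{pr:nodal}
Some non-trivial linear combination of $u_3,u_4$ has at least three nodal domains in $C$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the $(-1)$-eigenplane of $R$. Along $x=0$ the vectors $u_x,\nu$ form a basis of $\Pi$, and $\langle u_{xy},\nu\rangle=1$. So $u_x(0,y)$ is a closed curve in $\Pi\setminus\{0\}$ with strictly monotone argument. The same is true for $x=a$. Hence every linear combination $f$ of $u_3,u_4$ has at least two critical zeros on each component of $\partial C$.

We claim that some $f\ne0$ has a critical zero in the interior of $C$. Suppose the contrary, and consider the $1$-form
$$
\eta=\frac{u_3\,du_4-u_4\,du_3}{\sin^2(\pi x/a)} .
$$
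It is smooth on $C$, and $\eta(\partial_y)\ne0$ on $\partial C$ by the monotonicity above. Let $p$ be an interior point. If $(u_3,u_4)(p)\ne0$, then $f=u_3(p)u_4-u_4(p)u_3$ vanishes at $p$, so $df(p)\ne0$ and $\eta(p)\ne0$. If $(u_3,u_4)(p)=0$, then $u_3,u_4$ are local coordinates at $p$, and $p$ is a zero of $\eta$ of index $+1$. The second case occurs at the fixed point $a/2$ of $\sigma$. By the Poincar\'e--Hopf theorem the sum of the indices is $\chi(C)=0$, a contradiction.

Regard the function $f$ just found as a Laplace eigenfunction on the torus $\tS$. It satisfies $f\circ r=-f$, so it has at least six critical zeros: four on $\partial C$, one inside $C$, and the mirror image of the last. Its nodal set is a graph whose vertices are the critical zeros, each of degree at least four \cite{cheng}. By Euler's formula $f$ has at least six nodal domains on $\tS$. One half of them lie in $C$.
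\end{proof}

\begin{proposition}\label{pr:dirichlet}
The Dirichlet problem for $-\Delta-|A|^2-2$ on $C$ has at least three negative eigenvalues on $\sigma$-even functions and at least three on $\sigma$-odd functions.
\end{proposition}

\begin{proof}
The functions $\nu_1,\nu_2$ are independent $\sigma$-even eigenfunctions with eigenvalue $-2$. The first Dirichlet eigenvalue is simple, so it is less than $-2$, and its eigenfunction is $\sigma$-even. This proves the first statement.

The functions $u_3,u_4$ are $\sigma$-odd Dirichlet eigenfunctions of $-\Delta$ with eigenvalue $2$. Let $f$ be as in Proposition~\ref{pr:nodal}, and let $D$ be one of its nodal domains in $C$. The function equal to $f$ on $D\cup\sigma D$ and to zero elsewhere is $\sigma$-odd and has Rayleigh quotient $2$. It vanishes on an open set, so it is not an eigenfunction. Hence the lowest $\sigma$-odd eigenvalue of $-\Delta$ is less than $2$. We obtain a three-dimensional space of $\sigma$-odd functions on which $\int_C|\nabla f|^2\leqslant2\int_Cf^2$. Since $|A|>0$, the second statement follows.
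\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:sym}]
A function on $C$ vanishing on $\partial C$ extends to an odd $H^1$ function on $\tS$, and the extension doubles its quadratic form.

\textit{Case 1:} $\omega_x\not\equiv0$. Extend in this way $\omega_x|_C$ and six eigenfunctions given by Proposition~\ref{pr:dirichlet}. We get a seven-dimensional space on which $Q\leqslant0$, and $Q$ vanishes only on the multiples of the extension of $\omega_x|_C$. This extension equals $\omega_x$ on $C$ and $-\omega_x$ on $\iota C$. By unique continuation it is not a Jacobi field. Part~3) of Claim~\ref{cl:basic} gives $\Ind(\Sigma)\geqslant7$.

\textit{Case 2:} $\omega_x\equiv0$. Translations in $x$ commute with $\iota$ and with the Jacobi operator. So the negative eigenspace has a basis consisting of functions of $y$ and of pairs
$$
g(y)\cos(j\pi x/a),\quad g(y)\sin(j\pi x/a),\qquad j\geqslant1 .
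$$
The extension of a $\sigma$-even function changes sign under $r$. By Proposition~\ref{pr:dirichlet} there are at least three such pairs.

It remains to find an odd function $g(y)$ with $Q(g)<0$. The Fourier coefficients of the components of $u$ with respect to $x$ solve
$$
-g''+(j\pi/a)^2g=2e^{2\omega}g .
$$
The function $\omega(y)$ is even, so the odd parts of these coefficients are solutions too. They cannot all vanish, since otherwise $u_y(x,0)=0$. A non-zero real odd solution satisfies $\int_0^b(g'^2-2e^{2\omega}g^2)\,dy\leqslant0$. Hence $Q(g)<0$.
\end{proof}

\subsection{Extended frames and Killing fields}

Let $\mathcal G$ be the group of smooth loops $\{|\zeta|=1\}\to SL_2(\C)$, and let $\mathcal U$ be the subgroup of $SU(2)$-valued loops. Let $\mathcal P$ be the subgroup of loops $B$ which extend holomorphically to the unit disk, with $B(0)$ upper triangular with positive diagonal. The multiplication $\mathcal U\times\mathcal P\to\mathcal G$ is a diffeomorphism \cite[Chapter~8]{pressley}. We denote the unitary factor of $G\in\mathcal G$ by $[G]$. With $\epsilon=\diag(1,-1)$, the formulas
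$$
\kappa(G)=\epsilon G\epsilon,\qquad\theta(G)(\zeta)=\epsilon\,\overline{G(\bar\zeta)}\,\epsilon
$$
define involutions of $\mathcal G$ preserving $\mathcal U$ and $\mathcal P$. We apply the same formulas to matrix-valued loops and $1$-forms.

To a real function $\omega$ on $\C$ we assign the form $\Omega=U\,dz+V\,d\bar z$, where
$$
U=\frac12\begin{pmatrix}\omega_z&i\zeta^{-1}e^{\omega}\\ ie^{-\omega}&-\omega_z\end{pmatrix},\qquad
V=\frac12\begin{pmatrix}-\omega_{\bar z}&ie^{-\omega}\\ i\zeta e^{\omega}&\omega_{\bar z}\end{pmatrix}.
$$
We write $U=\zeta^{-1}U_{-1}+U_0$ and $V=V_0+\zeta V_1$. Equation \eqref{eq:sinh} is equivalent to $d\Omega+\Omega\wedge\Omega=0$. A solution $F\colon\C\to\mathcal U$ of $dF=F\Omega$ is called an \emph{extended frame} of $\omega$. Direct differentiation shows that
\begin{equation}\label{eq:sym}
F|_{\zeta=1}\,(F|_{\zeta=-1})^{-1}\colon\C\to SU(2)=\Sph^3
\end{equation}
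is a minimal immersion with normal $F|_{\zeta=1}\,i\epsilon\,(F|_{\zeta=-1})^{-1}$ and fundamental forms \eqref{eq:forms}. The next fact is the usual dressing construction.

\begin{claim}\label{cl:dress}
If $F$ is an extended frame and $G\in\mathcal G$, then $[GF]$ is an extended frame of some solution of \eqref{eq:sinh}.
\end{claim}

\begin{proof}
Write $GF=F'B$, and let $\beta,\beta^{-1}$ be the diagonal entries of $B$ at $\zeta=0$. Then
$$
F'^{-1}dF'=B\Omega B^{-1}-dB\,B^{-1}=U'dz+V'd\bar z .
$$
The loop $V'$ is holomorphic in the disk and upper triangular at $0$. The loop $U'$ has polar part $\z@@@$
\end{proof}

\end{document}
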